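\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}[prop]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\FL}{\mathrm{FL}}
\newcommand{\FH}{\mathrm{FH}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calz}{\mathcal{Z}}
\newcommand{\calm}{\mathcal{M}}

\title{A group of type FL that is not of type FH}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a three-dimensional group of type $\FL$ which has no free cocompact action on an acyclic complex. The same group shows that $\FP_n$ does not imply $\FH_n$ for any $n\geq 3$.
\end{abstract}

\maketitle

A group $G$ is of \emph{type $\FP$} if the trivial module $\IZ$ has a finite resolution by finitely generated projective $\IZ G$-modules, and of \emph{type $\FL$} if these modules can be chosen free. It is of \emph{type $\FP_n$} if $\IZ$ has a projective resolution which is finitely generated in degrees at most $n$. Such resolutions usually come from group actions. Let $R$ be a non-zero commutative ring. Following Bestvina and Brady \cite{BB}, we say that $G$ is of \emph{type $\FH_n(R)$} if it acts freely and cocompactly on a CW-complex whose reduced homology with coefficients in $R$ vanishes in degrees less than $n$. It is of \emph{type $\FH(R)$} if the complex can be chosen $R$-acyclic. We omit $R$ when $R=\IZ$. Writing $\mathrm{F}$ for the existence of a finite classifying space, we have
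\[\mathrm{F}\Longrightarrow \FH\Longrightarrow \FL\Longrightarrow \FP\qquad\text{and}\qquad \FH_n\Longrightarrow\FP_n.\]

Bestvina and Brady showed that the first arrow cannot be reversed, using kernels of homomorphisms from right-angled Artin groups onto $\IZ$. Serre asked whether $\FP$ implies $\FL$, and this holds for every group satisfying the Farrell-Jones conjecture. Gandini and R\"uping \cite{GR} proved that the conjecture is inherited by graph products. They proposed to study the analogues of the Bestvina-Brady kernels in graph products, and observed that these cannot separate $\FL$ from $\FP$ when the vertex groups satisfy the conjecture.

The Farrell-Jones conjecture does not address the middle arrow. To our knowledge it has been open since \cite{BB} whether $\FL$ implies $\FH$, and whether $\FP_n$ implies $\FH_n$. Both implications hold for finitely presented groups, and the groups of type $\FP$ constructed in \cite{BB, Dav98, Lea, BL} are all of type $\FH$. We combine a kernel as above with a graph product of groups of order two to answer both questions negatively.

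\begin{mainthm} There is a group $G$ with the following properties.
\begin{enumerate}
\item It is of type $\FL$, it has a three-dimensional classifying space, and it is a duality group of dimension three.
\item It is not of type $\FH_3(R)$ for any non-zero commutative ring $R$.
\end{enumerate}
\end{mainthm}

Neither occurrence of the number three can be lowered, see Proposition~\ref{known}(\ref{known:low}).

The classifying space of $G$ is a finite complex $K$ with cones attached along copies of an infinite complex $T$ which has the homology of a $2$-sphere. So algebraically each cone is a single $3$-cell, and $G$ is of type $\FL$. The group $\pi_1(T)$ is perfect, but in every finite stage of $T$ the $2$-dimensional class is detected by a nilpotent quotient. This makes the cohomology class of the $3$-cell a kind of Massey product at infinity. We choose $K$ so that there are no classes from which a finite model could form this product.

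The method of deleting vertices from a CAT(0) complex is modelled on Leary's branched covers \cite{Lea}. The reflection trick and the way we compute its cohomology with compact supports are due to Davis \cite{Dav83, Dav98}. The link between second homology and nilpotent quotients goes back to Stallings \cite{Sta} and Dwyer \cite{Dwy}.

\section{Preliminaries}

For a finite flag complex $L$ let $A_L$ and $W_L$ be the graph products of copies of $\IZ$ and of $\IZ/2$ over its $1$-skeleton. For a possibly empty simplex $\sigma$ let $A_\sigma\leq A_L$ be the free abelian group generated by its vertices. The \emph{building} $X_L$ is the cube complex whose vertices are the cosets $gA_\sigma$ and whose cubes are the intervals $[gA_\sigma,gA_\tau]$ with $\sigma\subseteq\tau$. Such a cube has dimension $|\tau|-|\sigma|$, and its stabilizer $gA_\sigma g^{-1}$ fixes it pointwise. The vertices $gA_\emptyset$ are the elements of $A_L$, and their links are copies of $L$.

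Let $Y$ be a finite flag complex with vertex set $S$ and put $W=W_Y$. For $s\in S$ let $Y^s$ be the closed star of $s$ in the barycentric subdivision of $Y$, and for $\sigma\subseteq S$ put $Y^\sigma=\bigcup_{s\in\sigma}Y^s$. This is a regular neighborhood of the full subcomplex spanned by $\sigma$. For a complex $Y'\supseteq Y$ let $U(Y')$ be the quotient of $W\times Y'$ by the identifications $(w,y)\sim(ws,y)$ for $y\in Y^s$. The images $wY'$ of the subspaces $\{w\}\times Y'$ are the \emph{chambers}.

We collect the known facts that we need.

\begin{prop}\label{known}
\begin{enumerate}
\item\label{known:cat} The building $X_L$ is CAT(0). If $L'$ is a full subcomplex of $L$, then $X_{L'}$ is convex in $X_L$.
\item\label{known:borel} Let a group $H$ act cocompactly on a complex $X$. Suppose that the stabilizer of every $i$-cell fixes it pointwise and is free abelian of rank at most $d-i$. Then $X\times_H EH$ is homotopy equivalent to a finite complex of dimension at most $d$.
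\item\label{known:sc} Consider a finite presentation with cyclically reduced relators of length $\ell$. Suppose that every word which can be read from two different positions in the cyclic relators and their inverses is shorter than $\ell/6$. Then the presentation complex is aspherical.
\item\label{known:cham} List the elements $w_1=1,w_2,\ldots$ of $W$ by non-decreasing word length, and let $\sigma_m=\{s\in S: |w_ms|<|w_m|\}$. Then $\sigma_m$ is a simplex of $Y$, non-empty for $m>1$. The chamber $w_mY'$ meets the union of the earlier chambers in $w_mY^{\sigma_m}$ and the union of the later chambers in $w_mY^{S\setminus\sigma_m}$. The commutator subgroup $W'$ has finite index in $W$ and acts freely on $U(Y')$.
\item\label{known:low} Groups of type $\FP_2$ are of type $\FH_2$. Groups of type $\FL$ and cohomological dimension at most two are of type $\FH$.
\end{enumerate}
\end{prop}
\begin{proof}
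The building is CAT(0) by \cite{CD}, and $X_{L'}$ is convex because its vertex links are full in those of $X_L$. For (\ref{known:borel}) see \cite[Section 6.1]{Geo}. Statement (\ref{known:sc}) is the asphericity of $C'(1/6)$ presentations without proper powers \cite{CCH}. For (\ref{known:cham}) see \cite[Chapter 8]{Dav08}; the intersections are as stated because every coset of a finite special subgroup has a unique shortest and a unique longest element.

The first homology of a Cayley graph of a group of type $\FP_2$ is a finitely generated module, and we can attach one orbit of $2$-cells for each generator. In the second case of (\ref{known:low}) this module is stably free. It becomes free after adding redundant generators to the group, and attaching $2$-cells along a basis gives an acyclic complex.
\end{proof}

Let $k$ be a field. We call a group \emph{$k$-nilpotent} if it has a finite central series whose factors are finite-dimensional $k$-vector spaces.

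\begin{lemma}\label{extend} Let $P$ be a $k$-nilpotent group.
\begin{enumerate}
\item\label{extend:pair} If $(X,A)$ is a CW-pair with $H^2(X,A;k)=0$, then every map $A\to BP$ extends to $X$.
\item\label{extend:end} Let $X$ be a locally finite simplicial complex with $H^2_c(X;k)=0$, and let $h$ be a map from the complement of a compact subset of $X$ to $BP$. Then there is a map $X\to BP$ which agrees with $h$ on a subcomplex containing all but finitely many simplices.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $BP$ as a finite tower of principal fibrations $BP_{i+1}\to BP_i$ with fibers $K(V_i,1)$, where $P_0=1$ and each $V_i$ is a finite-dimensional vector space. Given a map $X\to BP_i$ and a lift over $A$, the obstruction to extending the lift lies in $H^2(X,A;V_i)$ and is natural in $A$. This proves (\ref{extend:pair}). In (\ref{extend:end}) the colimit of the groups $H^2(X,A;V_i)$ over all cofinite subcomplexes $A$ is zero. So at each of the finitely many steps the obstruction vanishes once $A$ is replaced by a smaller cofinite subcomplex.
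\end{proof}

Let $F_2$ be the free group on $a$ and $b$.

\begin{lemma}\label{magnus} Let $r$ be a non-trivial element of $[F_2,F_2]$, let $\Pi$ be the presentation complex of $\langle a,b\mid r\rangle$, and let $\alpha\in H_2(\Pi)$ be the class of the $2$-cell. Then there are a $k$-nilpotent group $P$, a class $\omega\in H^2(P;k)$ and a map $h:\Pi\to BP$ with $\langle h^*\omega,\alpha\rangle\neq0$.
\end{lemma}
\begin{proof}
Let $\mathfrak m$ be the ideal generated by $x$ and $y$ in the ring $k\langle\langle x,y\rangle\rangle$ of non-commutative power series. The Magnus expansion $a\mapsto 1+x$, $b\mapsto 1+y$ is injective over every field. Hence $r$ expands as $1+r_m$ plus terms of higher degree, where $r_m\neq0$ is homogeneous of some degree $m\geq1$. The subgroup $1+kr_m\cong k$ is central in $1+\mathfrak m/\mathfrak m^{m+1}$. Let $P$ be the quotient and let $\omega$ be the class of this central extension. The powers of $\mathfrak m$ show that $P$ is $k$-nilpotent. The expansion defines $h$. Up to sign $\langle h^*\omega,\alpha\rangle$ is the element of the central subgroup $k$ represented by $r$, which is $1$.
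\end{proof}

\section{A special graph of groups}

Our first aim is to place an infinite mapping telescope inside a finite complex in such a way that it can be coned off aspherically.

\begin{lemma}\label{psi} There is an injective endomorphism $\psi$ of $F_2$ with image in $[F_2,F_2]$ such that the presentation complex of $\langle a,b\mid\psi^n(a),\psi^n(b)\rangle$ is aspherical for every $n\geq1$.
\end{lemma}
\begin{proof}
Let $\psi(a)$ be the reduced form of
\[a^{-1}\Big(\prod_{i=2}^{101}a^i\,b^{i+100}\,a^{-i}\,b^{-i-100}\Big)\,a,\]
and obtain $\psi(b)$ from it by interchanging $a$ and $b$. Call the four words $\psi(a^{\pm1})$, $\psi(b^{\pm1})$ \emph{blocks}. They have length $\ell=40600$, and the block $\psi(x)$ begins and ends with the letter $x$. Thus there is no cancellation when $\psi$ is applied to a reduced or cyclically reduced word. In particular $\psi$ is injective.

Two consecutive interior syllables determine the block and their position in it. Indeed, the longer one determines $i$ and tells $\psi(a^{\pm1})$ from $\psi(b^{\pm1})$, while their order and signs distinguish the eight remaining possibilities. Syllables have length at most $201$. So a word of length greater than $p=603$ occurs at most once in the four blocks.

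Let $p_n$ be the supremum of the lengths of the words which can be read from two different positions in the four cyclic words $\psi^n(a^{\pm1})$, $\psi^n(b^{\pm1})$. Then $p_0=0$. Let $w$ be such a word for some $n\geq1$. Each of its two readings cuts $w$ at the ends of blocks.

Suppose that the readings start at different distances from the beginning of a block. Then every uncut stretch of $w$ has length at most $p$. As $\ell>2p$, each reading makes at most one cut, and $|w|\leq 3p$. Suppose instead that they start at the same distance. Then every block which $w$ meets in more than $p$ letters is the same in both readings. These blocks form the image under $\psi$ of a word which can be read from two different positions at level $n-1$, so $|w|\leq \ell p_{n-1}+2p$.

Hence $p_n\leq\ell p_{n-1}+3p$, which gives $p_n/\ell^n\leq 3p/(\ell-1)<1/6$. Now apply Proposition~\ref{known}(\ref{known:sc}).
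\end{proof}

We also write $\psi$ for the corresponding self-map of the rose with two petals. Let $T^\pm$ be its mapping telescope indexed by $\IZ$, and let $T^+\subset T^\pm$ be the part from level $0$ on. This inclusion is a homotopy equivalence. Both telescopes are acyclic, since $\psi$ induces the zero map on first homology.

\begin{definition} A map $f:T\to Y$ of connected complexes is a \emph{filling} if its mapping cone $C_f=Y\cup_f CT$ is aspherical and the following holds. If $v$ is a lift of the cone point to the universal cover $\widetilde C_f$, then the inclusion of its link $T\to \widetilde C_f\setminus\{v\}$ has a left homotopy inverse.
\end{definition}

Being a filling is unaffected by changing $f$ by a homotopy, or by composing it with homotopy equivalences.

\begin{lemma}\label{fill} There is a filling $T^+\to B$, where $B$ is a finite complex of dimension at most two.
\end{lemma}
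\begin{proof}
Triangulate a mapping cylinder of $\psi$ so that both ends carry the same triangulation of the rose, and subdivide barycentrically. We obtain a two-dimensional flag complex $M$, a flag graph $\Lambda$, and embeddings $i_0,i_1:\Lambda\to M$ onto full subcomplexes, which are the source and the target of the cylinder. Consider the HNN extension
\[E=\langle A_M,t\mid t^{-1}i_1(x)\,t=i_0(x)\text{ for all vertices }x\text{ of }\Lambda\rangle.\]
Let $\chi:E\to\IZ$ send $t$ and all vertices of $M$ to $1$, and let $N$ be its kernel.

The group $E$ acts on the tree of spaces $X$ over its Bass-Serre tree with vertex spaces $X_M$ and edge spaces $X_\Lambda\times[0,1]$. By Proposition~\ref{known}(\ref{known:cat}) and the gluing theorem \cite[Chapter II.11]{BH}, the cube complex $X$ is CAT(0). Its vertices with trivial stabilizer are the elements of $E$, and an edge joins $g$ to $gt$. These edges form disjoint lines, one for every coset $g\langle t\rangle$. Since $\chi(t)=1$, the group $N$ permutes the lines freely and transitively. Each line is a geodesic, because the $1$-Lipschitz projection to the Bass-Serre tree maps it isometrically.

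The closed $\frac12$-neighborhoods of the lines are disjoint and contractible. The frontier of one of them consists of a copy $M_n$ of $M$ for each $n\in\IZ$, together with cylinders $\Lambda\times[0,1]$ joining $i_1(\Lambda)\subset M_n$ to $i_0(\Lambda)\subset M_{n+1}$. We identify it up to homotopy with $T^\pm$. Let $X^\circ$ be the complement of the open $\frac12$-neighborhoods of all lines, and let
\[f:T^\pm\to B=X^\circ\times_N EN\]
be given by the frontier around a fixed line $\gamma$.

The mapping cone of $f$ has a regular covering with deck group $N$, obtained from $X^\circ\times EN$ by coning off every frontier. Map this covering to $X$ by projecting to $X^\circ$ and extending over each cone into the corresponding neighborhood. This is a homotopy equivalence, so the mapping cone is aspherical and the covering is universal. After deleting the cone point belonging to $\gamma$ and collapsing the punctured cone to its base, we obtain a map to the complement of the open $\frac12$-neighborhood of $\gamma$. That complement retracts to its frontier along the geodesics to the nearest points of $\gamma$. Thus $f$ is a filling, and so is its restriction to $T^+$.

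It remains to find a finite model for $B$. By radial projection $X^\circ$ deformation retracts equivariantly to the subcomplex of cubes which miss all lines. Its cubes are the intervals $[gA_\sigma,gA_\tau]$ with $\sigma\neq\emptyset$ in the vertex spaces, and the products of such intervals with $[0,1]$ in the edge spaces. Their stabilizers in $E$ are conjugates of $A_\sigma$, which $\chi$ maps onto $\IZ$. Hence $N$ acts cocompactly on this subcomplex, with free abelian stabilizers of rank $|\sigma|-1$. The sum of this rank and the dimension of the cube is $|\tau|-1\leq2$ in a vertex space, and $|\tau|\leq 2$ in an edge space. So Proposition~\ref{known}(\ref{known:borel}) applies.
\end{proof}

Now let $T$ be obtained from $T^+$ by attaching a disc along the loop $a$ at level $0$. For $1\leq j<\infty$ let $T_j$ be the finite subcomplex consisting of the disc and the levels from $0$ to $j$, and put $T_\infty=T$. We record three properties.
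\begin{enumerate}
\item[(T1)] The reduced homology of $T$ is $\IZ$, concentrated in degree two. It is generated by a cellular cycle $\alpha$ in $T_1$ in which the disc has coefficient one.
\item[(T2)] For finite $j$ the complex $T_j$ is homotopy equivalent to the presentation complex of $\langle a,b\mid\psi^j(a)\rangle$, and $\alpha$ corresponds to the $2$-cell.
\item[(T3)] For finite $j$ the complex $T\cup CT_j$ is aspherical.
\end{enumerate}
The first two are immediate from the construction. For the third note that $T_{j+n}\cup CT_j$ is homotopy equivalent to the mapping cone of $\psi^n$, which is aspherical by Lemma~\ref{psi}.

\begin{lemma}\label{chamber} There is a filling $f:T\to Y$, where $Y$ is the barycentric subdivision of a finite three-dimensional simplicial complex and $H_i(Y,Y\setminus\{y\})=0$ for all $y\in Y$ and $i\leq2$.
\end{lemma}
\begin{proof}
Take the filling $T^+\to B$ of Lemma~\ref{fill} and attach a disc to $B$ along the image of $a$. This gives a map $T\to B'$. Its mapping cone arises from the old one by attaching a $3$-ball along a disc in its boundary, so it has the same homotopy type. Up to homotopy, the punctured universal cover changes by attaching a disc along the loop $a$ in the link of the puncture. The left homotopy inverse extends over this disc by the identity. So $T\to B'$ is a filling.

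We may assume that $B'$ is a simplicial complex of dimension at most two which is not a point. For each vertex $x$ attach a cone along the union of the edges of $B'$ containing $x$. These unions are trees, so the resulting complex $B''$ is homotopy equivalent to $B'$. Every edge of $B''$ lies in a triangle. The link of a new vertex is a tree. In the link of an old vertex $x$, the apex belonging to $x$ is joined to all old vertices, and every other apex is joined to an old vertex. So all vertex links are connected, and the local homology of $B''$ vanishes in degrees less than two. Let $Y$ be the barycentric subdivision of a triangulation of $B''\times[0,1]$.
\end{proof}

\section{Reflections}

Fix $f:T\to Y$ as in Lemma~\ref{chamber}, and assume that $f$ is cellular. Being a barycentric subdivision, $Y$ is flag. For $1\leq j\leq\infty$ put
\[Y_j=Y\cup_f CT_j,\qquad U=U(Y),\qquad U_j=U(Y_j),\qquad K=U/W',\qquad K_j=U_j/W'.\]
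Thus $K$ is a finite complex, and $K_j$ is obtained from it by attaching one cone on $T_j$ to each of its finitely many chambers. Let $G_j=\pi_1(K_j)$. The group of the theorem is
\[G=G_\infty=\operatorname{colim}_{j<\infty}G_j.\]

Let $\calc(j)$ be the cellular chain complex of the universal cover of $K_j$. In every cone of the universal cover, the cone on $\alpha$ is a $3$-chain $\beta$ whose boundary lies over $K$. Let $\cald(j)\subset\calc(j)$ be the subcomplex spanned by these chains and by the cells lying over $K$. It is a complex of finitely generated free $\IZ G_j$-modules of length three. It is obtained from $\cald(1)$ by extension of scalars.

\begin{lemma}\label{FL} The complex $K_\infty$ is a three-dimensional classifying space for $G$, and $\cald(\infty)$ is a free resolution of $\IZ$.
\end{lemma}
\begin{proof}
By Proposition~\ref{known}(\ref{known:cham}), the space $U_\infty$ is built by attaching copies of the aspherical complex $Y_\infty$ one at a time along the contractible subcomplexes $Y^{\sigma_m}$. So $U_\infty$ and $K_\infty$ are aspherical, and $\calc(\infty)$ is a free resolution of $\IZ$. Up to a shift of degree, $\calc(\infty)/\cald(\infty)$ is a direct sum of copies of the augmented chain complex of $T$ modulo $\IZ\alpha$. This is acyclic by (T1).
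\end{proof}

The reflections were introduced for the sake of the next lemma.

\begin{lemma}\label{vanish} For every covering $\widehat U\to U$ and every abelian group $A$ we have $H^i_c(\widehat U;A)=0$ for $i\leq2$.
\end{lemma}
\begin{proof}
Let $V_m\subseteq \widehat U$ be the preimage of the union of the chambers $w_nY$ with $n>m$. The compactly supported cochains of $\widehat U$ are the increasing union of those of the pairs $(\widehat U,V_m)$. By Proposition~\ref{known}(\ref{known:cham}), the successive quotients are the compactly supported cochains of coverings of pairs $(Y,Y^{S\setminus\sigma})$, where $\sigma$ is a simplex of $Y$. So it suffices to show that such a pair has no cohomology in degrees at most two with any local coefficients. This is clear for $\sigma=\emptyset$, since $Y^S=Y$.

Otherwise $\sigma$ is a chain $\tau_0\subset\dots\subset\tau_n$ of simplices of the complex of which $Y$ is the subdivision. Let $L_i$ be the full subcomplex of $Y$ spanned by $S\setminus\{\tau_0,\ldots,\tau_i\}$. Then $Y^{S\setminus\sigma}$ deformation retracts to $L_n$. For $i\geq1$ the link of the vertex $\tau_i$ in $L_{i-1}$ is a join. One factor is the full subcomplex of the subdivided sphere $\partial\tau_i$ spanned by all vertices except $\tau_0,\ldots,\tau_{i-1}$. This factor is a deformation retract of the complement of a closed simplex in the sphere, so it is contractible. Hence $L_i\subset L_{i-1}$ is a homotopy equivalence, and we may replace our pair by $(Y,L_0)$. By excision its cohomology is the local cohomology of $Y$ at the vertex $\tau_0$, with constant coefficients. This vanishes in degrees at most two by Lemma~\ref{chamber}.
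\end{proof}

\section{The obstruction}

Fix a field $k$. We first show that the nilpotent quotient which detects $\alpha$ in $T_j$ extends from the link of a cone point to the whole complement of that point, in a suitable covering.

\begin{lemma}\label{detect} For every finite $j$ there are a covering $K^\sharp\to K_j$ which factors through $U_j$, a cone point $v\in K^\sharp$, a $k$-nilpotent group $P$, a class $\omega\in H^2(P;k)$ and a map $h:K^\sharp\setminus\{v\}\to BP$ such that $h^*\omega$ is non-zero on the cycle $\alpha$ in the link of $v$.
\end{lemma}
\begin{proof}
Consider spaces with a distinguished cone point whose link is $T_j$. Call a map between two of them \emph{sharp} if the distinguished point is the only preimage of the distinguished point, and the map identifies conical neighborhoods of these points. Compositions of sharp maps are sharp. Pulling back a covering along a sharp map gives a sharp map between the coverings, for any choice of a lift of the distinguished point of the target.

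Let $Q=T\cup CT_j$ and choose a cone point $v$ in its universal cover $\widetilde Q$. Since $\widetilde Q$ is contractible by (T3), excision shows that the inclusion of the link $T_j\to\widetilde Q\setminus\{v\}$ is a homology isomorphism. By (T2) and Lemma~\ref{magnus} there are $P$, $\omega$ and a map $T_j\to BP$ which detects $\alpha$. By Lemma~\ref{extend}(\ref{extend:pair}) this map extends to $\widetilde Q\setminus\{v\}$. So it is enough to find a sharp map from a covering of $U_j$ to $\widetilde Q$.

Let $\widehat Y_j$ be the preimage of $Y_j$ in the universal cover $\widetilde Y_\infty$, and distinguish one of its cone points. Since $f$ is a filling, there is a map from the complement of this point in $\widetilde Y_\infty$ to $T$ which is the projection to $T$ on the upper half of the punctured cone. Use this map on $\widehat Y_j$ outside the upper half of the cone, and stretch the upper half over the cone in $Q$. This defines a sharp map $\widehat Y_j\to Q$.

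Next we define a retraction $\rho:U_j\to Y_j$ onto the chamber of the identity, one chamber at a time. For $m>1$ retract $w_mY_j$ onto its contractible subcomplex $w_mY^{\sigma_m}$, on which $\rho$ is already defined. By induction $\rho$ maps $U$ and all cones except the first into $Y$. So $\rho$ is sharp.

Pull back $\widehat Y_j\to Y_j$ along $\rho$. The resulting covering of $U_j$ has a sharp map to $\widehat Y_j$, and hence to $Q$. Pulling back $\widetilde Q\to Q$ along this map gives $K^\sharp$.
\end{proof}

With these data let $c\in H^3_c(K^\sharp;k)$ be the image of $h^*\omega$ under
\[H^2(K^\sharp\setminus\{v\};k)\to H^3(K^\sharp,K^\sharp\setminus\{v\};k)\to H^3_c(K^\sharp;k).\]
Let $\calm$ be the permutation $kG_j$-module on the fiber of $K^\sharp\to K_j$. For a finite complex mapping to $K_j$, cohomology with coefficients in $\calm$ is the compactly supported cohomology of the pullback of $K^\sharp$. In particular $c\in H^3(K_j;\calm)$. The next two lemmas show that $\cald(j)$ behaves differently from the chain complex of any finite complex.

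\begin{lemma}\label{algebra} We have $H^2(\cald(j);\calm)=0$, and the restriction of $c$ to $H^3(\cald(j);\calm)$ is non-zero.
\end{lemma}
\begin{proof}
Let $\overline{\cald}$ be the quotient of $\cald(j)$ by the chains lying over $K$. It is concentrated in degree three and spanned by the chains $\beta$. The part of $K^\sharp$ over $K$ is a covering of $U$, so $H^2(K;\calm)=0$ by Lemma~\ref{vanish}. In the exact sequence
\[0\to H^2(\cald(j);\calm)\to H^2(K;\calm)\to H^3(\overline{\cald};\calm)\to H^3(\cald(j);\calm)\]
the first term therefore vanishes and the last map is injective. The class $c$ is represented by a cellular cocycle supported on the open cone at $v$. Its value on the chain $\beta$ in that cone is $\pm\langle h^*\omega,\alpha\rangle\neq0$. So it defines a non-zero element of $H^3(\overline{\cald};\calm)$.
\end{proof}

\begin{lemma}\label{geometry} Let $Z$ be a finite simplicial complex and let $g:Z\to K_j$ be a map. If $H^2(Z;\calm)=0$, then $g^*c=0$.
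\end{lemma}
\begin{proof}
Let $Z^\sharp$ be the pullback of $K^\sharp$. The induced map $g^\sharp:Z^\sharp\to K^\sharp$ is proper, so $hg^\sharp$ is defined outside a compact set. We have $H^2_c(Z^\sharp;k)=0$. By Lemma~\ref{extend}(\ref{extend:end}), the restriction of $hg^\sharp$ to some cofinite subcomplex $A$ extends to $Z^\sharp$. Hence the pullback of $\omega$ to $A$ is the restriction of a class on $Z^\sharp$, and its image in $H^3(Z^\sharp,A;k)$ is zero. This image represents $g^*c$.
\end{proof}

\begin{proof}[Proof of the Theorem]
By Lemma~\ref{FL} the group $G$ is of type $\FL$ and has a three-dimensional classifying space. The preimage of $K$ in the universal cover of $K_\infty$ is a covering of $U$, and $\cald(\infty)$ differs from its chain complex only by generators of degree three. So Lemma~\ref{vanish} gives $H^i(G;\IZ G\otimes A)=0$ for all $i\neq3$ and all abelian groups $A$. By \cite[Theorem VIII.10.1]{Bro}, $G$ is a duality group of dimension three.

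Suppose that $G$ is of type $\FH_3(R)$. An augmented complex of free $R$-modules which is exact up to degree two is split in that range. So $G$ is of type $\FH_3(k)$ for a residue field $k$ of $R$. We obtain a finite simplicial complex $Z$ and a cellular map $g:Z\to K_\infty$ such that the pullback of the universal cover has no reduced homology over $k$ in degrees at most two. The image of $g$ lies in $K_j$ for all large $j$. For these $j$, and for $j=\infty$, let $\calz(j)$ be the chain complex over $k$ of the pullback of the universal cover of $K_j$. From now on we also take $\calc(j)$ and $\cald(j)$ with coefficients in $k$.

The complexes $\calc(\infty)$ and $\cald(\infty)$ are free resolutions of $k$, the latter has length three, and the augmented complex $\calz(\infty)$ is exact up to degree two. So for $j=\infty$ there are chain maps
\[\varphi:\cald(j)\to\calz(j),\qquad\theta:\calz(j)\to\cald(j)\]
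with the following properties.
\begin{enumerate}
\item[(a)] The map $g_*\varphi$ is chain homotopic to the inclusion $\cald(j)\to\calc(j)$.
\item[(b)] There are homomorphisms $\eta_i:\calz(j)_i\to\calz(j)_{i+1}$ for $i\leq2$ such that $\mathrm{id}-\varphi\theta=\partial\eta+\eta\partial$ in degrees at most two.
\end{enumerate}
Both $\cald(\infty)$ and $\calz(\infty)$ are finitely generated and free. Thus these maps and homotopies involve finitely many cells of $K_\infty$ and finitely many elements of $kG$, subject to finitely many equations. Since $kG=\operatorname{colim}kG_j$, there are chain maps satisfying (a) and (b) for some finite $j$.

Take $\calm$ and $c$ for this $j$. By (b) the identity of $H^2(Z;\calm)$ factors through $H^2(\cald(j);\calm)$, which vanishes by Lemma~\ref{algebra}. Hence $g^*c=0$ by Lemma~\ref{geometry}. On the other hand, by (a) the class $\varphi^*g^*c$ is the restriction of $c$ to $\cald(j)$, which is non-zero by Lemma~\ref{algebra}. This is a contradiction.
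\end{proof}

\begin{rem}
A group is of type $\FP_2$ exactly when it is the quotient of a finitely presented group by a perfect normal subgroup. The theorem shows that this description has no analogue one degree higher: no finitely presented group maps onto $G$ with a kernel $H$ satisfying $H_1(H)=H_2(H)=0$. Otherwise the second homology of the corresponding covering of a finite presentation complex would be spherical by Hopf's theorem, and finitely generated because $G$ is of type $\FP_3$. Attaching finitely many orbits of $3$-cells would then show that $G$ is of type $\FH_3$.

The kernel $N$ in Lemma~\ref{fill} is itself of type $\FH$, since $T^+$ is acyclic. We do not know whether the kernel of a homomorphism from a group of type $\mathrm{F}$ onto $\IZ$ can be of type $\FL$ without being of type $\FH$. Nor do we know whether a Poincar\'e duality group can fail to be of type $\FH$. Such a group could not act freely and cocompactly on any acyclic manifold.
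\end{rem}

\end{document}
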